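\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}

\newcommand{\defeq}{\vcentcolon=}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\imag}{\mathrm{i}}
\newcommand{\comp}{\mathsf{c}}
\newcommand{\1}{\mathbf{1}}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Directed polymers with complex weights]{The three phases of directed polymers with complex weights in finite dimensions}
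\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a tree, the normalized partition function of a directed polymer with complex weights is Biggins' martingale at a complex parameter, and its phase diagram was found by Derrida, Evans and Speer. We investigate the model on $\Z^d$ and show that, subject to moment conditions, every weight distribution belongs to exactly one of three phases. In one phase, the partition function divided by its mean converges to a non-zero limit. In another, it is asymptotically Gaussian with a random variance. These two limit theorems characterize their phases, apart from one critical case each. In the remaining, frozen phase, the partition function is exponentially smaller than any of its moments suggests. For $d\leq 2$ only the frozen phase occurs, whereas for every $d\geq3$ all three do. As applications, we obtain the sign transition of Nguyen, Spivak and Shklovskii for $d \geq 3$ and the limiting distribution of the Fisher zeros of the Gaussian directed polymer.

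\smallskip
\noindent{\bf Subclass:} MSC 60K37 $\cdot$ MSC 60F05 $\cdot$ MSC 82B44
\end{abstract}

\maketitle

\section{Introduction}

Attach an independent copy of a complex random variable $\zeta$ to each site of the space-time lattice $\N_0\times\Z^d$. The weight of a directed nearest-neighbor path is the product of the variables it visits, and the partition function $Z_n$ is the average weight of the paths of length $n$ from the origin. For positive $\zeta$, this is the classical directed polymer in a random environment \cite{Comets}. For other $\zeta$, the paths interfere. Weights of random sign were proposed in \cite{NSS} as a model of hopping conduction, and weights $e^{\beta\omega}$ with $\beta \in \C$ arise in the study of the complex zeros of the classical partition function.

If the lattice is replaced by a tree, then $Z_n/\E[Z_n]$ is Biggins' martingale at a complex parameter. Cook and Derrida \cite{CD} and Derrida, Evans and Speer \cite{DES} found three phases in this mean-field model. The partition function is governed by its mean in phase I, by a few extremal paths in phase II, and by its variance in phase III. The convergence of the martingale is treated in \cite{Biggins,KM}, and Iksanov, Kolesko and Meiners \cite{IKM} described its fluctuations.

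The question behind the mean-field theory is whether this picture holds on $\Z^d$, and in which dimensions. The proofs for trees rest on the independence of disjoint subtrees, which the lattice lacks. The proofs for classical polymers rest on positivity: discarding paths gives lower bounds, and size-biasing gives a spine. Neither works for complex weights.

The aim of this paper is to answer the question. We prove that there are exactly three phases on $\Z^d$, we give limit theorems for phases I and III, and we show that these two phases exist if and only if $d\geq3$. A comparison with earlier work, and a list of what remains open, can be found at the end of Section~\ref{sec:results}.

\section{Model description and main results}\label{sec:results}

\subsection{Model description}

\subsubsection*{The model.}
Let $d\geq1$ and let $\zeta(n,x)$, $n\in\N_0$, $x\in\Z^d$, be independent copies of a complex random variable $\zeta$. Our standing assumption is that
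\begin{equation}\tag{A}\label{eq:A}
\zeta\text{ is not a.\,s.\ constant},\quad \E[|\zeta|^q]<\infty\text{ for all }q>0,\quad \E[\log|\zeta|]>-\infty .
\end{equation}
Set $m\defeq\E[\zeta]$ and $\sigma^2\defeq\E[|\zeta-m|^2]>0$. Let $\F_n\defeq\sigma(\zeta(k,x):k<n,\,x \in \Z^d)$ and $\F_\infty\defeq\sigma(\bigcup_n\F_n)$. We write $P$ for the transition operator of the simple random walk $(S_n)_{n\in\N_0}$ on $\Z^d$, $E$ for its expectation and $p_n\defeq P^n\delta_0$. Define
\begin{equation}\label{eq:recursion}
Y_0\defeq\delta_0,\qquad Y_{n+1}\defeq P\big(\zeta(n,\cdot)Y_n\big),\qquad
Z_n\defeq\sum_{x}Y_n(x)=E\bigg[\prod_{k=0}^{n-1}\zeta(k,S_k)\bigg].
\end{equation}
Omitting the weight of the origin, as is customary, only divides $Z_n$ by $\zeta(0,0)$.

\subsubsection*{Moments.}
Let $R_d\defeq\sum_{j\geq1}p_{2j}(0)$, which is finite iff $d\geq3$. If $\sigma^2R_d>|m|^2$, let $\Lambda$ be the unique solution in $(|m|^2,\infty)$ of
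\begin{equation}\label{eq:Lambda}
\sigma^2\sum_{j\geq1}|m|^{2(j-1)}\Lambda^{-j}p_{2j}(0)=1 .
\end{equation}
Otherwise, let $\Lambda\defeq|m|^2$. Throughout, $0^0 \defeq 1$.

\begin{proposition}\label{Prop:phi}
For each $q>0$, the limit
\begin{equation*}
\varphi(q)\defeq\lim_{n\to\infty}\frac1n\log\E[|Z_n|^q]
\end{equation*}
exists and is finite. With $\varphi(0) \defeq 0$, the function $\varphi$ is convex, $\varphi(1)\geq\log|m|$ and $\varphi(2)=\log\Lambda$. The decreasing limit $F\defeq\lim_{q\downarrow0}\varphi(q)/q$ is finite.
\end{proposition}

We call $F$ the \emph{free energy}. Markov's inequality gives $\limsup_{n}\frac1n\log|Z_n|\leq F$ a.\,s., and Theorem~\ref{Thm:free energy} shows that $F$ is the almost sure limit when the law of $\zeta$ is regular. The moments that grow at the rate prescribed by $F$ are those of order at most
\begin{equation*}
q_*\defeq\sup\{q\geq0:\varphi(q)=qF\}.
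\end{equation*}

\subsection{Main results}

\subsubsection*{Example.}
We first describe what the results say about the most familiar case.

\begin{example}[Gaussian environment at complex temperature]\label{Exa:Gaussian}
Let $\zeta=e^{\beta\omega}$ with standard normal $\omega$ and $\beta=\theta+\imag\eta\neq0$. Then $m=e^{\beta^2/2}$ and $\Lambda=|m|^2e^{\psi(|\beta|^2)}$. Here, $\psi(h)$ is the positive solution of $(e^h-1)\sum_{j\geq1}e^{-j\psi}p_{2j}(0)=1$ if there is one, and $\psi(h)=0$ otherwise.

For $d\leq2$, the whole punctured plane belongs to phase II. For $d\geq3$, the plane splits into three sets with non-empty interior.
\begin{itemize}
\item Phase I contains the disc $|\beta|^2\leq\log(1+1/R_d)$. In this phase, $F=\frac12\Real(\beta^2)$.
\item Phase II contains the wedges $|\theta|-|\eta|>\sqrt{2\log(2d)}$.
\item Phase III contains the half-strips $|\theta|\leq\theta_0$, $|\eta|\geq\eta_0$ for some $\theta_0,\eta_0>0$. In this phase, $F=\frac12\Real(\beta^2)+\frac12\psi(|\beta|^2)$.
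\end{itemize}
The counting measure of the zeros of $\beta\mapsto Z_n$, divided by $n$, converges to a deterministic measure. The limit vanishes in the interior of phase I. In the interior of phase III, it has the density $\frac1\pi(\psi'(h)+h\psi''(h))$, where $h=|\beta|^2$. We verify these claims at the end of Section~\ref{sec:zeros}.
\end{example}

\subsubsection*{The three phases.}
Our first result holds in all dimensions.

\begin{theorem}[Trichotomy]\label{Thm:trichotomy}
Exactly one of the following three statements is true.
\begin{enumerate}
\item[\rm(I)] $m\neq0$, $F=\log|m|$ and $q_*>1$.
\item[\rm(II)] $\varphi(q)>qF$ for all $q>0$.
\item[\rm(III)] $\Lambda>|m|^2$, $F=\frac12\log\Lambda$ and $q_*>2$.
\end{enumerate}
\end{theorem}

We say that $\zeta$ is in phase I, II or III, accordingly. By convexity, $\zeta$ is in phase I iff $\varphi(q)=q\log|m|$ for some $q>1$. This is the lattice form of Biggins' condition \cite[Theorem~1]{Biggins}. Likewise, $\zeta$ is in phase III iff $\Lambda>|m|^2$ and $\varphi(q)=\frac q2\log\Lambda$ for some $q>2$.

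\subsubsection*{The regime in which the mean dominates.}
If $m\neq0$, then $W_n\defeq Z_n/m^n$, $n \in \N_0$, is a complex martingale with mean one.

\begin{theorem}[Phase I]\label{Thm:I}
Suppose that $m\neq0$.
\begin{enumerate}[\rm(a)]
\item If $\zeta$ is not in phase I, then $\limsup_{n\to\infty}\big|\log|W_n|\big|=\infty$ a.\,s.
\item If $\zeta$ is in phase I and $\sigma^2R_d\neq|m|^2$, then $W_n$ converges a.\,s.\ and in $L^q$ for some $q>1$, and its limit is a.\,s.\ non-zero.
\end{enumerate}
\end{theorem}

\subsubsection*{The Gaussian regime.}
Suppose that $\Lambda>|m|^2$ and put
\begin{equation}\label{eq:N}
Q(y)\defeq\sum_{j\geq0}\Big(\frac{|m|^2}{\Lambda}\Big)^{j}\|P^jy\|_2^2,\qquad N_n\defeq\frac{Q(Y_n)}{\Lambda^nQ(\delta_0)} .
\end{equation}
We shall see that $(N_n)_{n \in \N_0}$ is a nonnegative martingale, and we denote its limit by $N_\infty$. It takes over the role that Biggins' martingale at twice the real part of the parameter plays on a tree. We call $\zeta$ \emph{$L^4$-critical} if $\E[N_n^2]$ is unbounded but $O(n)$.

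Multiplying $\zeta$ by a constant, we may assume that either $\zeta$ is real, or no non-zero multiple of $\zeta$ is real. Let $X$ be independent of $\F_\infty$. In the first case, $X$ is real standard normal. In the second, it is rotation invariant complex normal with $\E[|X|^2]=1$.

\begin{theorem}[Phase III]\label{Thm:III}
Suppose that $\Lambda>|m|^2$.
\begin{enumerate}[\rm(a)]
\item Jointly with every $\F_\infty$-measurable random variable,
\begin{equation*}
\frac{Z_n}{\E[|Z_n|^2]^{1/2}}\to\sqrt{N_\infty}\,X\quad\text{in distribution as }n\to\infty .
\end{equation*}
\item If $\zeta$ is not in phase III, then $N_\infty=0$ a.\,s., and $\E[|Z_n|]/\E[|Z_n|^2]^{1/2}$ tends to zero exponentially fast.
\item If $\zeta$ is in phase III and not $L^4$-critical, then $N_n\to N_\infty$ in $L^q$ for some $q>1$, and $N_\infty>0$ a.\,s.
\end{enumerate}
\end{theorem}

Thus, apart from the critical case, the cancellation between the paths is either exactly of square-root order, with a Gaussian limit, or exponentially stronger.

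\subsubsection*{The role of the dimension.}
Let $\zeta_*$ be uniformly distributed on $\{-1,1\}$ if $\zeta$ is real, and on the unit circle otherwise. For $\E[|\zeta|^2]=1$, set
\begin{equation*}
\Delta(\zeta)\defeq\max_{0\leq i,j\leq2}\big|\E[\zeta^i\bar\zeta^j]-\E[\zeta_*^i\bar\zeta_*^j]\big| .
\end{equation*}

\begin{theorem}[Critical dimension]\label{Thm:dimension}
\begin{enumerate}[\rm(a)]
\item If $d\leq2$, then every $\zeta$ is in phase II.
\item If $d\geq3$, then every $\zeta$ with $\sigma^2R_d\leq|m|^2$ is in phase I. Further, there is a $\Delta_d>0$ such that every $\zeta$ with $\E[|\zeta|^2]=1$ and $\Delta(\zeta)<\Delta_d$ is in phase III and satisfies $\sup_n\E[N_n^2]<\infty$.
\end{enumerate}
\end{theorem}

\begin{example}[Random signs]
In the model of Nguyen, Spivak and Shklovskii, $\Prob(\zeta=-1)=x=1-\Prob(\zeta=1)$ with $x\in(0,\frac12]$. Let $d\geq3$. As $x\downarrow0$, we have $\sup_n\Var[W_n]\to0$, so $\lim_n\Prob(Z_n>0)$ is close to $1$ for small $x$. For all $x$ in a neighborhood of $\frac12$, Theorems~\ref{Thm:III} and \ref{Thm:dimension} give $\Prob(Z_n>0)\to\frac12$. Hence there is a sign transition. For $d\leq2$ and every $x$, the partition function is exponentially smaller than its root mean square.
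\end{example}

\subsubsection*{Free energy and zeros.}
The last result requires that
\begin{equation}\tag{R}\label{eq:R}
\sup_{a\in\C}\E[|\zeta-a|^{-\nu}]<\infty\quad\text{for some }\nu\in(0,1] .
\end{equation}

\begin{theorem}\label{Thm:free energy}
If \eqref{eq:R} holds, then $\frac1n\log|Z_n|\to F$ a.\,s.\ and in $L^1$. In the situation of Example~\ref{Exa:Gaussian}, the counting measure of the zeros of $\beta\mapsto Z_n$, divided by $n$, converges vaguely in probability to $\frac1{2\pi}(\partial_\theta^2+\partial_\eta^2)F$, where the derivatives are distributional.
\end{theorem}

\subsubsection*{Related literature.}
Besides \cite{Biggins,DES,IKM,KM}, the mean-field theory includes limit theorems for the random energy model \cite{KK}, for branching Brownian motion \cite{HK} and for the continuous random energy model with weak correlations \cite{FHK}. Zeros of the partition function are studied in \cite{Derrida,KK}. Theorem~\ref{Thm:III}(a) is a lattice counterpart of the Gaussian case in \cite{IKM}, and we follow the same plan of proving that the conditional variance converges while the conditional pseudo-variance cancels.

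On $\Z^d$, the physics literature relies on replicas, simulations and rare-event arguments, see \cite{BLS,KH,MKSW,NSS}. The only rigorous results for complex weights known to us concern the region $\sigma^2R_d<|m|^2$, in which $W_n$ is bounded in $L^2$; see \cite[Theorem~6.2]{CY}.

For positive weights, Comets and Vargas \cite{CV} ($d=1$) and Lacoin \cite{Lacoin} ($d=2$) proved that $F<\log m$. Junk and Lacoin \cite{JL1,JL3} proved that $W_n\to0$ implies $F<\log m$. Junk \cite{Junk} and Junk and Lacoin \cite{JL2} related the integrability of $W_n$ to the exponential growth of its moments. We owe several ideas to these works. The event in the proof of Proposition~\ref{Prop:key}, and the use of repeated trials to make it likely, are those of \cite{JL1,JL3}. The finite-volume bound \eqref{eq:finite volume} goes back to \cite{CV}. The submartingale in Lemma~\ref{Lem:occupation} is a variant of the one in \cite{CH,JL1}. What replaces positivity here is the resampling of weights (Lemmas~\ref{Lem:one weight} and \ref{Lem:super}), and what replaces the spine is the function $H$ in Section~\ref{sec:trichotomy}. Condition \eqref{eq:R} is familiar from \cite{AM}.

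Some questions remain open. We do not prove non-degenerate limits in the two critical cases excluded from Theorems~\ref{Thm:I}(b) and \ref{Thm:III}(c). For positive weights, the first of them also needs a separate argument \cite{JL1,JL3}. We do not locate the phase boundaries for $d \geq 3$. In phase II, we obtain no limit law, and in particular we do not decide whether the sign of $Z_n$ equidistributes for $d\leq2$.

\section{Preliminaries}\label{sec:preliminaries}

\subsection{Notation}
The letters $c,C$ denote positive constants that may change from line to line. They may depend on $d$, on the law of $\zeta$ and on fixed exponents. We put $\xi\defeq\zeta-m$ and $\|y\|_q^q\defeq\sum_x|y(x)|^q$, also for $q<1$. Functions $y:\Z^d\to\C$ always have finite support, and $\E_y$ and $\Var_y$ refer to the recursion \eqref{eq:recursion} started from $Y_0=y$. If $Y_0=\delta_0$, then $Y_n$ is supported by at most $(2n+1)^d$ sites, so all its $\ell^r$-norms agree up to polynomial factors. Also $Y_n\neq0$ a.\,s., since only one path leads to $ne_1$.

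Multiplying $\zeta$ by $a\neq0$ adds $\log|a|$ to each of $\varphi(q)/q$, $F$, $\log|m|$ and $\frac12\log\Lambda$. It changes neither $q_*$ nor $W_n$ nor $N_n$. We use this to normalize $\zeta$.

\subsection{Two decompositions}
Let $U_1^{k,x}\defeq P\delta_x$ and $U_{t+1}^{k,x}\defeq P(\zeta(k+t,\cdot)U_t^{k,x})$. The function $U_t^{k,x}$ depends only on the $\zeta(j,w)$ with $k<j<k+t$ and $|w-x|_1<t$. It is a translate of a copy of $U_t\defeq U_t^{0,0}$. We have
\begin{equation}\label{eq:restart}
Y_{k+t}=\sum_x\zeta(k,x)Y_k(x)U_t^{k,x},\qquad t\geq1 .
\end{equation}
In particular, $Y_t=\zeta(0,0)U_t$ if $Y_0=\delta_0$. Next, apply the identity $\prod_{j<t}z_j=m^t+\sum_{j<t}m^j(z_j-m)\prod_{j<i<t}z_i$ along each path. For $Y_0=y$, this gives
\begin{equation}\label{eq:first noise}
Y_t=m^tP^ty+\sum_{j=0}^{t-1}\sum_xm^jP^jy(x)\,\xi(j,x)\,U_{t-j}^{j,x}.
\end{equation}
Listed in order of decreasing $j$, the terms of the double sum are martingale differences. Hence, with $r_0\defeq\delta_0$ and $r_t(x)\defeq\sigma^2\E[|U_t(x)|^2]$,
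\begin{equation}\label{eq:intensity}
\E_y[|Y_t|^2]=\sum_{j=0}^t|m|^{2j}\,r_{t-j}*|P^jy|^2 .
\end{equation}
Taking $y=p_1$, we find the renewal equation
\begin{equation}\label{eq:renewal}
r_t=\sum_{j=1}^tf_j*r_{t-j},\qquad\text{where}\quad f_j(x)\defeq\sigma^2|m|^{2(j-1)}p_j(x)^2 .
\end{equation}
Let $b_t\defeq\sum_xr_t(x)$ and $\bar f_j\defeq\sum_xf_j(x)=\sigma^2|m|^{2(j-1)}p_{2j}(0)$. If $\Lambda>|m|^2$, the renewal theorem yields
\begin{equation}\label{eq:mu}
\Lambda^{-t}b_t\to1/\mu,\qquad\text{where}\quad\mu\defeq\sum_{j\geq1}j\bar f_j\Lambda^{-j}<\infty .
\end{equation}
Otherwise $b_t\leq|m|^{2t}$, and $\sum_t|m|^{-2t}b_t<\infty$ iff $\sigma^2R_d<|m|^2$.

\subsection{Lower bounds without positivity}

\begin{lemma}\label{Lem:one weight}
There is a $c_0\in(0,1)$ such that $\Prob(\|a+\zeta b\|\geq c_0\|b\|)\geq c_0$ for every seminorm $\|\cdot\|$ on a complex vector space and all vectors $a,b$.
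\end{lemma}

\begin{proof}
Choose $c_0$ and two discs at distance at least $2c_0$, each of which contains $\zeta$ with probability at least $c_0$. If $\|a+zb\|<c_0\|b\|$ for some $z$ in one disc, then $\|a+z'b\|\geq c_0\|b\|$ for all $z'$ in the other.
\end{proof}

We usually apply the lemma to \eqref{eq:restart}, conditionally on all weights but $\zeta(k,x)$ and with $b=Y_k(x)U_t^{k,x}$. Applied to $Z_{n+1}=\sum_x\zeta(n,x)Y_n(x)$, it gives
\begin{equation}\label{eq:Z vs Y}
c_0^{1+q}\,\E[\|Y_n\|_\infty^q]\leq\E[|Z_{n+1}|^q]\leq\E[\|Y_{n+1}\|_1^q].
\end{equation}

\begin{lemma}\label{Lem:super}
Let $2\leq r<\infty$ and $0<q\leq r$. There is a $c_{q,r}>0$ such that, with $\alpha_t\defeq c_{q,r}\E[\|U_t\|_r^q]$,
\begin{equation*}
\E_y[\|Y_t\|_r^q]\geq\alpha_t\|y\|_r^q\quad\text{for all }y\text{ and }t\geq1 .
\end{equation*}
\end{lemma}

\begin{proof}
Let $Y_t'$ be obtained from $Y_t$ by replacing $\zeta(0,\cdot)$ with an independent copy $\zeta'(0,\cdot)$. Then $\E_y[\|Y_t-Y_t'\|_r^q]\leq2^{q+1}\E_y[\|Y_t\|_r^q]$. By \eqref{eq:restart}, $Y_t-Y_t'$ has the law of $\sum_x\varepsilon_xy(x)V_x$, where $V_x\defeq(\zeta(0,x)-\zeta'(0,x))U_t^{0,x}$ and the $\varepsilon_x$ are independent symmetric signs. Kahane's inequality \cite[Theorem~4.7]{LT} states that all moments of the norm of a Rademacher sum are comparable. Together with $\E_\varepsilon[|\sum_x\varepsilon_xa_x|^r]\geq\sum_x|a_x|^r$, used in each coordinate, it gives
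\begin{equation*}
\E_\varepsilon\Big[\Big\|\sum_x\varepsilon_xy(x)V_x\Big\|_r^q\Big]\geq c\Big(\sum_x|y(x)|^r\|V_x\|_r^r\Big)^{q/r}\geq c\,\|y\|_r^q\sum_x\frac{|y(x)|^r}{\|y\|_r^r}\|V_x\|_r^q .
\end{equation*}
The last step is Jensen's inequality. Now take expectations.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:phi}]
Lemma~\ref{Lem:super} with $r=\max(q,2)$ and $y=U_k$ gives $\alpha_{k+t}\geq\alpha_k\alpha_t$. Hence $\frac1t\log\alpha_t$ converges. By \eqref{eq:Z vs Y}, $\varphi(q)$ exists, and it is also the exponential growth rate of $\E[\|Y_n\|_r^q]$ and of $\E[\|U_n\|_r^q]$ for every $r$. H\"older's inequality shows that $\varphi$ is convex. By Jensen's inequality, $\varphi(q)\leq\log\E[|\zeta|^q]$ for $q\geq1$, and $\varphi(1)\geq\log|m|$. The lower bound $\|Y_n\|_\infty\geq|Y_n(ne_1)|$ gives $\varphi(q)/q\geq\E[\log|\zeta|]-\log(2d)$. Finally, $\varphi(2)$ is the growth rate of $b_t$ and is at least $2\log|m|$, so it equals $\log\Lambda$.
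\end{proof}

For $q\leq1$, the subadditivity of $x\mapsto x^q$ shows that $n\mapsto\E[\|Y_n\|_q^q]$ is submultiplicative. Therefore,
\begin{equation}\label{eq:finite volume}
\varphi(q)\leq\frac1n\log\E[\|Y_n\|_q^q]\quad\text{for all }q\in(0,1]\text{ and }n\geq1 .
\end{equation}

\subsection{Consequences of the sign of $\varphi$}

\begin{lemma}\label{Lem:stopping}
Let $2\leq r<\infty$, $0<q\leq r$ and $\varphi(q)\leq0$. Then there is a $C$ such that $\E[\|Y_\tau\|_r^q;\tau<\infty]\leq C$ for all stopping times $\tau$.
\end{lemma}

\begin{proof}
By Lemma~\ref{Lem:super}, for $n\geq1$,
\begin{equation*}
\frac{\E[|\zeta|^q]}{c_{q,r}}\,\alpha_n=\E[\|Y_n\|_r^q]\geq\sum_{k<n}\E[\|Y_k\|_r^q;\tau=k]\,\alpha_{n-k}.
\end{equation*}
Multiply by $z^n$ with $0<z<1$ and sum over $n$. The series $\sum_{n \geq 1}\alpha_nz^n$ is positive and finite, so we may divide by it. Then let $z\uparrow1$.
\end{proof}

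\begin{lemma}\label{Lem:LD}
Let $q\geq0$, $\varepsilon>0$ and $\varphi(q+\varepsilon)>0$. Then there are arbitrarily large $u$ and integers $1 \leq s\leq C\log u$ such that
\begin{equation*}
\E\big[\|U_s\|_\infty^q;\|U_s\|_\infty\geq u\big]\geq u^{-2\varepsilon}.
\end{equation*}
\end{lemma}

\begin{proof}
For some $a>0$ and all large $s$, we have $\E[\|U_s\|_\infty^{q+\varepsilon}]\geq e^{2as}$. Define $u_0$ by $u_0^{q+\varepsilon}=e^{as}$. If the asserted inequality failed for all $u\geq u_0$, then
\begin{equation*}
\E[\|U_s\|_\infty^{q+\varepsilon}]\leq u_0^{q+\varepsilon}+\sum_{j\geq0}(2^{j+1}u_0)^\varepsilon(2^ju_0)^{-2\varepsilon}\leq e^{as}+C,
\end{equation*}
which is false for large $s$. So it holds for some $u\geq u_0$, and then $s\leq C\log u$.
\end{proof}

\begin{lemma}\label{Lem:occupation}
Let $r\in\{2,4\}$, $0<q<r$ and $\varphi(q)\leq0<\varphi(r)$. For $v>1$, let $\tau_v\defeq\inf\{n:\|Y_n\|_r\geq v\}$. Then
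\begin{equation*}
\Prob(\tau_v<\infty)\leq Cv^{-q}\quad\text{and}\quad\E\Big[\sum_{k<\tau_v}\|Y_k\|_r^r\Big]\leq Cv^{r-q}.
\end{equation*}
\end{lemma}

\begin{proof}
The first bound follows from Lemma~\ref{Lem:stopping}. Since $\varphi(r)>0$, Lemma~\ref{Lem:super} provides a $T$ with $\E_y[\|Y_T\|_r^r]\geq2\|y\|_r^r$ for all $y$. The function $J(y)\defeq\sum_{t<T}\E_y[\|Y_t\|_r^r]$ satisfies $J(y)\leq C\|y\|_r^r$ and
\begin{equation*}
\E_y[J(Y_1)]-J(y)=\E_y[\|Y_T\|_r^r]-\|y\|_r^r\geq\|y\|_r^r .
\end{equation*}
Fix $n$, and put $\tau\defeq\tau_v\wedge n$ and $\Sigma\defeq\E[\sum_{k<\tau}\|Y_k\|_r^r] < \infty$. Optional stopping gives $\Sigma\leq C\,\E[\|Y_\tau\|_r^r]$. For $K>1$,
\begin{equation*}
\E[\|Y_\tau\|_r^r]\leq(Kv)^{r-q}\,\E[\|Y_\tau\|_r^q]+(Kv)^{-r}\sum_{k \geq 0}\E\big[\|Y_{k+1}\|_r^{2r};k<\tau\big].
\end{equation*}
We have $\E_y[\|Y_1\|_r^{2r}]\leq\E[|\zeta|^{2r}]\,\|y\|_r^{2r}$, and $\|Y_k\|_r<v$ for $k<\tau$. With Lemma~\ref{Lem:stopping}, we infer $\Sigma\leq C(Kv)^{r-q}+CK^{-r}\Sigma$. Choose $K$ with $CK^{-r}\leq\frac12$ and let $n\to\infty$.
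\end{proof}

\section{The trichotomy}\label{sec:trichotomy}

Theorem~\ref{Thm:trichotomy} is a consequence of the following proposition, which restricts the points at which a linear piece of $\varphi$ can end.

\begin{proposition}\label{Prop:key}
Let $q\in(0,2]$, and suppose that $q\leq1$ or $|m|<1$. If $\varphi(q)=0$ and $\varphi(q')>0$ for all $q'>q$, then $\varphi(q/2)<0$.
\end{proposition}

\begin{proof}
Let $K\defeq(3d+2)/q$ and $\varepsilon\defeq1/(4K)$. Take $u$ and $s$ as in Lemma~\ref{Lem:LD} with $u$ large, and let $n$ be the largest multiple of $s$ not exceeding $u^{1/K}$. Then
\begin{equation}\label{eq:parameters}
s\leq C\log n,\qquad u^{-2\varepsilon}\geq cn^{-1/2},\qquad\Prob(\|U_s\|_\infty\geq u)\leq Cu^{-q}\leq Cn^{-3d-2},
\end{equation}
where the last bound uses Lemma~\ref{Lem:stopping}. No constant in this proof depends on $u$.

\smallskip\noindent
\emph{Step 1: An almost superharmonic function.}
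Set $\beta_t\defeq\E[\|U_t\|_q^q]$ and $h\defeq\sum_{t\geq1}e^{-t/n}\beta_t$. Then $h\geq\beta_1/e$, and $h<\infty$ because $\varphi(q)=0$. Define
\begin{equation*}
H(y)\defeq\frac1h\sum_{t\geq0}e^{-t/n}\,\E_y[\|Y_t\|_q^q].
\end{equation*}
We claim that
\begin{equation}\label{eq:H}
\E_y[H(Y_s)]\leq e^{s/n}H(y)\quad\text{and}\quad c\|y\|_\infty^q\leq H(y)\leq C\|y\|_q^q .
\end{equation}
The first inequality is the Markov property. For the lower bound, apply Lemma~\ref{Lem:one weight} in each coordinate, with the weight at a maximizer of $|y|$. This gives $\E_y[\|Y_t\|_q^q]\geq c\|y\|_\infty^q\beta_t$. If $q\leq1$, the upper bound holds since \eqref{eq:restart} implies $\E_y[\|Y_t\|_q^q]\leq\E[|\zeta|^q]\,\|y\|_q^q\beta_t$. If $q\in(1,2]$, we use that complex martingale differences $d_i$ satisfy $\E[|\sum_id_i|^q]\leq4\sum_i\E[|d_i|^q]$, see \cite[Lemma~A.1]{IKM}. Applied to \eqref{eq:first noise} in each coordinate, this yields
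\begin{equation*}
\E_y[\|Y_t\|_q^q]\leq C\|y\|_q^q\Big(|m|^{tq}+\sum_{j<t}|m|^{jq}\beta_{t-j}\Big).
\end{equation*}
Since $|m|<1$, summation over $t$ gives the upper bound.

\smallskip\noindent
\emph{Step 2: A rare event carries a share of $H$.}
For $k\in\{0,s,\ldots,n-s\}$ and $|x|_\infty\leq n$, define
\begin{equation*}
B_{k,x}\defeq\{\|U_s^{k,x}\|_\infty\geq u\},\qquad A_k\defeq\bigcup_{|x|_\infty\leq n}B_{k,x},\qquad A\defeq\bigcup_kA_k .
\end{equation*}
Then $A_k\in\F_{k+s}$, and $\Prob(A)\leq Cn^{-2d-1}$ by \eqref{eq:parameters}. Condition on $\F_k$ and write $y\defeq Y_k$. Choose a coset of $(2s+1)\Z^d$ whose intersection $\Gamma$ with $[-n,n]^d$ satisfies $\sum_{x\in\Gamma}|y(x)|^q\geq(2s+1)^{-d}\|y\|_q^q$. The functions $U_s^{k,x}$, $x\in\Gamma$, are independent of each other and of $\F_{k+1}$. The events
\begin{equation*}
B_x'\defeq B_{k,x}\setminus\bigcup_{x'\in\Gamma\setminus\{x\}}B_{k,x'},\qquad x\in\Gamma,
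\end{equation*}
are disjoint subsets of $A_k$. We apply Lemma~\ref{Lem:one weight} to $\zeta(k,x)$, and then use independence and $\Prob(A_k)\leq\frac12$, to get
\begin{equation*}
\E\big[\|Y_{k+s}\|_\infty^q;B_x'\,\big|\,\F_k\big]\geq c|y(x)|^q\,\E\big[\|U_s^{k,x}\|_\infty^q;B_x'\,\big|\,\F_k\big]\geq c|y(x)|^qu^{-2\varepsilon}.
\end{equation*}
Summing over $x\in\Gamma$ and using both bounds in \eqref{eq:H}, we conclude that
\begin{equation*}
\E[H(Y_{k+s});A_k\,|\,\F_k]\geq cs^{-d}n^{-1/2}H(Y_k).
\end{equation*}

\smallskip\noindent
\emph{Step 3: Conclusion.}
For large $u$, the last inequality and \eqref{eq:H} give
\begin{equation*}
\E[H(Y_{k+s});A_k^\comp\,|\,\F_k]\leq\big(e^{s/n}-cs^{-d}n^{-1/2}\big)H(Y_k)\leq(1-n^{-2/3})H(Y_k).
\end{equation*}
Iterating over the $n/s$ blocks, we find $\E[\|Y_n\|_\infty^q;A^\comp]\leq C\exp(-n^{1/3}/s)$. On $A$, we use the Cauchy--Schwarz inequality and the bound $\E[\|Y_n\|_\infty^q]\leq C$ from Lemma~\ref{Lem:stopping}. Thus,
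\begin{equation*}
\E\big[\|Y_n\|_{q/2}^{q/2}\big]\leq C(2n+1)^d\Big(n^{-d-1/2}+\exp\big(-n^{1/3}/(2s)\big)\Big).
\end{equation*}
The right-hand side is less than $1$ for large $u$, and \eqref{eq:finite volume} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:trichotomy}]
The three statements exclude each other, and (II) means $q_*=0$. Suppose that $q_*>0$ and normalize so that $F=0$. Then $\varphi=0$ on $[0,q_*]$ and $\varphi>0$ on $(q_*,\infty)$. Proposition~\ref{Prop:key} with $q=q_*$ rules out $q_*\leq1$. Hence $|m|\leq e^{\varphi(1)}=1$. If $|m|=1$, then (I) holds. If $|m|<1$, the proposition also rules out $q_*\leq2$. Then $\log\Lambda=\varphi(2)=0$, and (III) holds.
\end{proof}

\section{The regime in which the mean dominates}

\begin{proof}[Proof of Theorem \ref{Thm:I}]
We normalize so that $m=1$.

(a) Suppose first that $\varphi(q)\leq0$ for some $q>0$, so that $F\leq0$. If $F=0$, then $q_*>0$, and Theorem~\ref{Thm:trichotomy} places $\zeta$ in phase I. Hence $F<0$ and $W_n\to0$ a.\,s.

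Now suppose that $\varphi(q)>0$ for all $q>0$. Take $u$ and $s$ from Lemma~\ref{Lem:LD} with $q=0$ and $\varepsilon=1/(4d+4)$, and put $n\defeq\lfloor u^{1/(d+1)}\rfloor$. Fix $\delta\in(0,1)$ and $k_0\in\N$. If $k\leq n$ and $|W_k|\geq\delta$, then $\|Y_k\|_\infty\geq\delta(2n+1)^{-d}$. We apply Lemma~\ref{Lem:one weight} at time $k$ and again at time $k+s$. With conditional probability at least $c_0^2u^{-2\varepsilon}\geq cn^{-1/2}$ given $\F_k$, we then have
\begin{equation*}
|W_{k+s+1}|\geq c_0^2\,\delta(2n+1)^{-d}u .
\end{equation*}
The right-hand side exceeds $1/\delta$ when $u$ is large. The interval $[k_0,n]$ contains at least $cn/\log n$ consecutive blocks of length $s+1$. Consequently,
\begin{equation*}
\Prob\big(\delta\leq|W_k|\leq1/\delta\text{ for all }k\geq k_0\big)\leq(1-cn^{-1/2})^{cn/\log n},
\end{equation*}
and this bound tends to zero as $u\to\infty$.

(b) The increment $W_{k+1}-W_k=\sum_x\xi(k,x)Y_k(x)$ has conditional variance $\sigma^2\|Y_k\|_2^2$. If $\sigma^2R_d<1$, then $\sum_tb_t<\infty$, and $(W_n)$ is bounded in $L^2$. If $\sigma^2R_d>1$, then $\varphi(2)>0$, and there is a $q\in(1,2)$ with $\varphi(q)=0$. Lemma~\ref{Lem:occupation} with $r=2$ and Doob's inequality give, for $v>1$,
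\begin{equation*}
\Prob\Big(\sup_n|W_n|>v\Big)\leq\Prob(\tau_v<\infty)+v^{-2}\sup_n\E[|W_{n\wedge\tau_v}|^2]\leq Cv^{-q}.
\end{equation*}
In both cases, $W_n$ converges a.\,s.\ and in $L^{q'}$ for some $q'>1$. The limit has mean one. By Lemma~\ref{Lem:zero-one} with $\|y\|_*=|\sum_xy(x)|$, it is a.\,s.\ non-zero.
\end{proof}

\section{The Gaussian regime}\label{sec:Gaussian}

In this section, $\Lambda>|m|^2$, and we normalize so that $\Lambda=1$. Then $|m|<1$, and $(j,x)\mapsto f_j(x)$ is a probability distribution on $\N\times\Z^d$ with exponential tails.

\subsubsection*{Quadratic martingales.}
We embed $Q$ in a family of quadratic forms, which will also be needed in Section~\ref{sec:dimension}. By the implicit function theorem, the equation
\begin{equation*}
\sum_{j,x}f_j(x)\Lambda_\kappa^{-j}\cos(\kappa\cdot x)=1
\end{equation*}
has a smooth, even, real solution $\Lambda_\kappa$ for $\kappa\in\R^d$ near zero, with $\Lambda_0=1$. In particular, $|\Lambda_\kappa-1|\leq C|\kappa|^2$. Fix $\kappa_0 \in (0,1)$ and $\rho<1$ such that $\Lambda_\kappa>0$ and $|m|^2/\Lambda_\kappa\leq\rho$ for $|\kappa|\leq\kappa_0$. For these $\kappa$, set
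\begin{equation*}
Q_\kappa(y)\defeq\sum_{j\geq0}\Big(\frac{|m|^2}{\Lambda_\kappa}\Big)^j\sum_xe^{\imag\kappa\cdot x}|P^jy(x)|^2 .
\end{equation*}
Notice that $Q_0=Q$ and $\|y\|_2^2\leq Q(y)\leq C\|y\|_2^2$.

\begin{lemma}\label{Lem:Q}
For all $y$ and $|\kappa|\leq\kappa_0$,
\begin{equation*}
\E_y[Q_\kappa(Y_1)]=\Lambda_\kappa Q_\kappa(y)\quad\text{and}\quad\Var_y[Q_\kappa(Y_1)]\leq C\|y\|_4^4 .
\end{equation*}
Moreover, $\int_{|\kappa|\leq\kappa_0}|Q_\kappa(y)|^2\,\mathrm d\kappa\leq C\|y\|_4^4$.
\end{lemma}

\begin{proof}
We have $\E_y[Q_\kappa(Y_1)]=|m|^2Q_\kappa(Py)+\sigma^2\sum_x|y(x)|^2Q_\kappa(P\delta_x)$. The first term equals $\Lambda_\kappa(Q_\kappa(y)-\sum_xe^{\imag\kappa\cdot x}|y(x)|^2)$. By the definition of $\Lambda_\kappa$, we also have $\sigma^2Q_\kappa(P\delta_x)=\Lambda_\kappa e^{\imag\kappa\cdot x}$. This proves the identity. By Lemma~\ref{Lem:range} and Minkowski's inequality, the standard deviation of $Q_\kappa(Y_1)$ is at most $C\sum_j\rho^j(j+1)^{d/2}\|y\|_4^2$. The last claim follows from Minkowski's inequality, Parseval's identity and $\|P^jy\|_4\leq\|y\|_4$.
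\end{proof}

The case $\kappa=0$ shows that $(N_n)$ is a martingale, and that the conditional variance of its increments is at most $C\|Y_n\|_4^4$.

\subsubsection*{Covariance calculations.}

\begin{lemma}\label{Lem:covariance}
As $n \to \infty$, we have $\|Y_n\|_\infty\to0$ a.\,s., and
\begin{equation*}
\|Y_n\|_2^2\to V\defeq Q(\delta_0)N_\infty/\mu\quad\text{in probability}.
\end{equation*}
If no non-zero multiple of $\zeta$ is real, then $\sum_xY_n(x)^2\to0$ in probability.
\end{lemma}

\begin{proof}
Equation \eqref{eq:Lambda} implies $1<\sigma^2/(1-|m|^2)$, that is, $\E[|\zeta|^2]>1$. So the support of $\zeta$ contains a point $z$ with $|z|>1$. With positive probability, all weights entering $U_t$ are close to $z$, and then $U_t$ is close to $z^{t-1}p_t$. Hence, for every $K$, there is a $t$ with $\Prob(\|U_t\|_\infty\geq K)>0$. By Lemma~\ref{Lem:one weight},
\begin{equation*}
\Prob(\|Y_{n+t}\|_\infty\geq c_0\delta K\,|\,\F_n)\geq c_0\,\Prob(\|U_t\|_\infty\geq K)\quad\text{on }\{\|Y_n\|_\infty\geq\delta\}.
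\end{equation*}
L\'evy's zero-one law now shows that $\sup_n\|Y_n\|_\infty=\infty$ a.\,s.\ on the event $\{\limsup_n\|Y_n\|_\infty>0\}$. This event is null because $(N_n)$ converges.

It follows that $\|Y_n\|_4^4\leq\|Y_n\|_\infty^2\|Y_n\|_2^2\to0$ a.\,s. Fix $t$. By Lemma~\ref{Lem:range}, each of $\|Y_{n+t}\|_2^2$ and $\sum_xY_{n+t}(x)^2$ differs from its conditional expectation given $\F_n$ by a term that tends to zero in probability as $n \to \infty$. From \eqref{eq:intensity} and \eqref{eq:mu},
\begin{equation*}
\E_y[\|Y_t\|_2^2]=\sum_{j=0}^t|m|^{2j}\|P^jy\|_2^2\,b_{t-j}=(1/\mu+o(1))\,Q(y)\quad\text{as }t\to\infty,
\end{equation*}
uniformly in $y$. Letting first $n\to\infty$ and then $t\to\infty$ proves the second claim.

In the same way, \eqref{eq:first noise} gives
\begin{equation*}
\E_y\Big[\sum_xY_t(x)^2\Big]=\sum_{j=0}^tm^{2j}\,\tilde b_{t-j}\sum_x(P^jy(x))^2 ,
\end{equation*}
where $\sum_t\tilde b_tz^t=1/(1-\sum_{j \geq 1}\tilde f_jz^j)$ and $\tilde f_j\defeq\E[\xi^2]m^{2(j-1)}p_{2j}(0)$. It suffices to show that $\tilde b_t\to0$, which holds if $\sum_j\tilde f_jz^j\neq1$ on the closed unit disc. Suppose that equality holds at $z=a^2$. Since $|\tilde f_j|\leq\bar f_j$ and $\sum_j\bar f_j=1$, we must have $\tilde f_jz^j=\bar f_j$ for all $j$. The case $j=1$ shows that $|a|=1$ and that $a\xi$ is real. The case $j=2$ then shows that $am$ is real. Thus $a\zeta$ is real, contrary to the assumption.
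\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:III}]
(a) Put $D_k\defeq\sum_x\xi(k,x)Y_k(x)$, so that $Z_{k+1}=mZ_k+D_k$. Since $\E[\|Y_k\|_2^2]\to Q(\delta_0)/\mu$, we have
\begin{equation}\label{eq:second moment}
\E[|Z_n|^2]\to\frac{\sigma^2Q(\delta_0)}{\mu(1-|m|^2)} .
\end{equation}
For $L\leq n$,
\begin{equation*}
Z_n=m^LZ_{n-L}+\sum_{k=n-L}^{n-1}m^{n-1-k}D_k .
\end{equation*}
The first term tends to zero in $L^2$ as $L\to\infty$, uniformly in $n$. Given $\F_k$, the variable $D_k$ is a weighted sum of i.i.d.\ centered random variables. Its conditional variance is $\sigma^2\|Y_k\|_2^2$, and its conditional second moment is $\E[\xi^2]\sum_xY_k(x)^2$. In the non-real case, Lemma~\ref{Lem:covariance} and the Lindeberg--Feller theorem give, for $a\in\C$,
\begin{equation*}
\E\big[e^{\imag\Real(aD_k)}\,\big|\,\F_k\big]\to e^{-|a|^2\sigma^2V/4}\quad\text{in probability as }k\to\infty .
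\end{equation*}
In the real case, the same holds for $a\in\R$ with $4$ replaced by $2$. Let $G$ be bounded and $\F_{k_0}$-measurable for some $k_0$. The variable $V$ is the limit of the $\F_{n-L}$-measurable variables $Q(Y_{n-L})/\mu$. Conditioning successively on $\F_{n-1},\ldots,\F_{n-L}$, we thus obtain
\begin{equation*}
\E\Big[G\exp\Big(\imag\Real\Big(a\sum_{k=n-L}^{n-1}m^{n-1-k}D_k\Big)\Big)\Big]\to\E\Big[G\exp\Big(-\frac{|a|^2\sigma^2V}{4}\sum_{j<L}|m|^{2j}\Big)\Big],
\end{equation*}
again with $2$ in place of $4$ in the real case. Let $L\to\infty$, use \eqref{eq:second moment}, and approximate bounded $\F_\infty$-measurable variables in $L^1$ by such $G$.

(b) We have $\varphi(1)\leq\varphi(2)/2=0$. If $\varphi(1)=0$, then $\varphi$ vanishes on $[0,2]$ by convexity. So $F=0>\log|m|$ and $q_*>0$, which puts $\zeta$ in phase III by Theorem~\ref{Thm:trichotomy}. Hence $\varphi(1)<0$, and both $\E[|Z_n|]$ and $\E[N_n^{1/2}]$ decay exponentially.

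(c) If $\varphi(4)\leq0$, then $\E[\|Y_n\|_4^4]\leq C$ by Lemma~\ref{Lem:stopping}, and so $\E[N_n^2]=O(n)$. As $\zeta$ is not $L^4$-critical, $(N_n)$ is bounded in $L^2$. If $\varphi(4)>0$, choose $q\in(2,4)$ with $\varphi(q)=0$. Lemma~\ref{Lem:occupation} with $r=4$ and Doob's inequality give, for $v>1$,
\begin{equation*}
\Prob\Big(\sup_nN_n>v^2\Big)\leq\Prob(\tau_v<\infty)+v^{-4}\sup_n\E[N_{n\wedge\tau_v}^2]\leq Cv^{-q}.
\end{equation*}
In both cases, $(N_n)$ converges in $L^{q'}$ for some $q'>1$, so $\E[N_\infty]=1$. Lemma~\ref{Lem:zero-one} with $\|\cdot\|_*=Q^{1/2}$ shows that $N_\infty>0$ a.\,s.
\end{proof}

\section{The role of the dimension}\label{sec:dimension}

\subsection{Dimensions one and two}
For $d\leq2$, we always have $\Lambda>|m|^2$. We first show that $N_n$ fluctuates at a definite rate. This needs an argument, since $|\zeta|$ may be constant. In the next two lemmas, $\Lambda=1$.

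\begin{lemma}\label{Lem:nondegenerate}
If $\kappa_0$ is small enough, then for all $|\kappa|\leq\kappa_0$ and $n\geq1$,
\begin{equation*}
\E\big[\Var[Q_\kappa(Y_{n+1})\,|\,\F_n]\big]\geq c\,\E[\|Y_{n-1}\|_4^4].
\end{equation*}
\end{lemma}

\begin{proof}
Define $T_w(y)\defeq\Real\big(y(w+e_1)\overline{y(w-e_1)}\big)$. It is enough to prove that
\begin{equation}\label{eq:two steps}
\Var_y[Q_\kappa(Y_1)]\geq c\sum_wT_w(y)^2\quad\text{and}\quad\sum_w\E_y[T_w(Y_1)^2]\geq c\|y\|_4^4 .
\end{equation}

Write $Q_\kappa(Y_1)=\sum_{x,x'}B_\kappa(x,x')\,\zeta(0,x)y(x)\,\overline{\zeta(0,x')y(x')}$ with the symmetric kernel
\begin{equation*}
B_\kappa(x,x')\defeq\sum_{j\geq0}\Big(\frac{|m|^2}{\Lambda_\kappa}\Big)^j\sum_we^{\imag\kappa\cdot w}p_{j+1}(w-x)p_{j+1}(w-x').
\end{equation*}
Substitute $\zeta=m+\xi$. Each pair $\{x,x'\}$ of distinct sites contributes the term $2B_\kappa(x,x')\Real\big(\xi(0,x)\overline{\xi(0,x')}\,y(x)\overline{y(x')}\big)$. These terms are orthogonal to each other and to all remaining terms, each of which involves at most one weight. The number $|B_\kappa(w+e_1,w-e_1)|$ does not depend on $w$, is continuous in $\kappa$, and is at least $(2d)^{-2}$ at $\kappa=0$. Further, for an independent copy $\xi'$ of $\xi$ and $z\in\C$,
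\begin{equation*}
2\,\E\big[(\Real(\xi\overline{\xi'}z))^2\big]=(\sigma^4+|\E[\xi^2]|^2)(\Real z)^2+(\sigma^4-|\E[\xi^2]|^2)(\Imag z)^2\geq\sigma^4(\Real z)^2 .
\end{equation*}
This gives the first inequality in \eqref{eq:two steps}.

For the second, call $w$ good if $y(w)\neq0$ and $|y(x)|\leq2d\,|y(w)|$ whenever $|x-w|_1=2$. There are at most $4d^2$ such $x$, so the other sites carry at most a quarter of $\|y\|_4^4$. By homogeneity and compactness, it therefore suffices to show that $T_w(Y_1)$ does not vanish a.\,s.\ when $y(w)=1$. The only common neighbor of $w+e_1$ and $w-e_1$ is $w$. Hence
\begin{equation*}
2d\,Y_1(w\pm e_1)=\zeta(0,w)+A_\pm,
\end{equation*}
where $\zeta(0,w)$, $A_+$ and $A_-$ are independent. Each $A_\pm$ is a linear combination of weights, so it is either zero or non-constant.

Suppose that $T_w(Y_1)=0$ a.\,s. Then $z+a_+$ and $z+a_-$ are orthogonal in $\R^2$ for all $z,a_+,a_-$ in the respective supports. This is impossible if $A_+=A_-=0$, so assume that $A_+$, say, is non-constant. Subtracting two values of $a_+$, we see that all $z+a_-$ lie on one line $\ell$ through the origin. Take distinct non-zero $z_1,z_2$ in the support of $\zeta$. Then $z_1-z_2\in\ell$. For $i=1,2$, some $z_i+a_-$ is non-zero, which forces $z_i+a_+\in\ell^\perp$ for all $a_+$. Thus also $z_1-z_2\in\ell^\perp$, a contradiction.
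\end{proof}

\begin{lemma}\label{Lem:phi(4)}
If $d\leq2$ and $\Lambda = 1$, then $\varphi(4)>0$.
\end{lemma}

\begin{proof}
Let $a_n\defeq\E[\|Y_n\|_4^4]$. The martingale $\Lambda_\kappa^{-n}Q_\kappa(Y_n)$ has orthogonal increments. So Lemmas~\ref{Lem:Q} and \ref{Lem:nondegenerate} give
\begin{align*}
a_n\geq c\int_{|\kappa|\leq\kappa_0}\E[|Q_\kappa(Y_n)|^2]\,\mathrm d\kappa
&\geq c\sum_{j=0}^{n-2}a_j\int_{|\kappa|\leq\kappa_0}\Lambda_\kappa^{2(n-2-j)}\,\mathrm d\kappa\\
&\geq c\sum_{j=0}^{n-2}a_j(n-j)^{-d/2}.
\end{align*}
Since $\sum_tt^{-d/2}=\infty$, there is a $z \in (0,1)$ with $c\sum_{t\geq2}t^{-d/2}z^t>1$. For this $z$, the inequality forces $\sum_na_nz^n=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:dimension}(a)]
Suppose that $\zeta$ is in phase I or III. In phase I, normalize so that $m=1$, and set
\begin{equation*}
r\defeq2,\qquad\lambda_\kappa\defeq\frac1d\sum_{i=1}^d\cos\kappa_i,\qquad M_n(\kappa)\defeq\lambda_\kappa^{-n}\sum_xe^{\imag\kappa\cdot x}Y_n(x).
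\end{equation*}
In phase III, normalize so that $\Lambda=1$, and set
\begin{equation*}
r\defeq4,\qquad\lambda_\kappa\defeq\Lambda_\kappa,\qquad M_n(\kappa)\defeq\lambda_\kappa^{-n}Q_\kappa(Y_n).
\end{equation*}
In both cases, $\varphi(r)>0$ and $\varphi(q)=0$ for some $q\in(r/2,r)$. So Lemma~\ref{Lem:occupation} applies.

Let $n$ be large and $|\kappa|\leq n^{-1/2}$. Then $c\leq\lambda_\kappa^j\leq C$ for $j\leq n$. Hence $(M_j(\kappa))_{j\leq n}$ is a martingale with $c \leq |M_0(\kappa)|\leq C$ whose increments have conditional variance at most $C\|Y_j\|_r^r$. Consequently, $\E[|M_{n\wedge\tau_v}(\kappa)|^2]\leq Cv^{r-q}$, and the Cauchy--Schwarz inequality gives
\begin{equation*}
\big|\E[M_{\tau_v}(\kappa);\tau_v\leq n]\big|\leq C\big(v^{r-q}v^{-q}\big)^{1/2}.
\end{equation*}
Since $2q>r$, we can fix $v$ such that the right-hand side is at most $|M_0(\kappa)|/2$ for all such $n$ and $\kappa$. Optional stopping yields $\E[|M_n(\kappa)|^2;\tau_v>n]\geq c$. We integrate over $|\kappa|\leq n^{-1/2}$, using Parseval's identity if $r=2$ and Lemma~\ref{Lem:Q} if $r=4$, and obtain
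\begin{equation*}
\E[\|Y_n\|_r^r;\tau_v>n]\geq cn^{-d/2}.
\end{equation*}
The right-hand side is not summable, which contradicts Lemma~\ref{Lem:occupation}.
\end{proof}

\subsection{Dimensions three and higher}

\begin{proof}[Proof of Theorem \ref{Thm:dimension}(b)]
If $\sigma^2R_d\leq|m|^2$, then $\varphi(2)=2\log|m|$, so $\zeta$ is in phase I.

For the second claim, consider a sequence of laws with $\Delta(\zeta)\to0$ that are either all real or all non-real. In the real case, all functions $y$ below are real. Then $m\to0$ and $\Lambda\to1/(2d)$. After normalizing so that $\Lambda=1$, the moments $\E[\zeta^i\bar\zeta^j]$, $i,j \leq 2$, converge to those of $\sqrt{2d}\,\zeta_*$. Constants below are uniform along the sequence, and $o(1)$ is uniform in $y$. We shall construct a function $\Psi\geq0$ such that, eventually,
\begin{equation}\label{eq:Lyapunov}
\E_y[\Psi(Y_1)]\leq\Psi(y)-c\|y\|_4^4 .
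\end{equation}
This implies $\sum_n\E[\|Y_n\|_4^4]<\infty$. Then $(N_n)$ is bounded in $L^2$, so $\E[N_\infty]=1$, and $\zeta$ is in phase III by Theorem~\ref{Thm:III}(b).

\smallskip\noindent
\emph{Step 1: The renewal function.}
By \eqref{eq:renewal}, $r_t(x)$ is the probability that a random walk on $\N_0\times\Z^d$ with step distribution $f$ visits $(t,x)$. We have $f_1\to p_1$ and $\bar f_j\leq C|m|^{2(j-1)}$, so $r_t\to p_t$ for each $t$. With probability at least $1-Ce^{-ct}$, the first $\lfloor t/2\rfloor$ steps have total duration at most $t$, and at least half of them have duration one. Given the durations, the displacements are independent, and those of duration one are simple random walk steps. Therefore,
\begin{equation}\label{eq:r bound}
\|r_t\|_2^2\leq\|r_t\|_\infty\leq C(1+t)^{-d/2}.
\end{equation}

\smallskip\noindent
\emph{Step 2: The function $\Psi$.}
Let $\gamma \geq 0$ be the symmetric, finitely supported function from Lemma~\ref{Lem:Green}, and put $\langle I,I'\rangle\defeq\sum_{x,x'}\gamma(x-x')I(x)I'(x')$. With $I_t^y\defeq\E_y[|Y_t|^2]$, define
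\begin{equation*}
\Psi(y)\defeq\sum_{t\geq0}\langle I_t^y,I_t^y\rangle .
\end{equation*}
This is finite by \eqref{eq:intensity} and \eqref{eq:r bound}, since $d\geq3$. As $\E_y[I_t^{Y_1}]=I_{t+1}^y$, we have
\begin{equation}\label{eq:drift}
\E_y[\Psi(Y_1)]-\Psi(y)=-\langle|y|^2,|y|^2\rangle+\sum_{t\geq0}\E_y[\langle\tilde I_t,\tilde I_t\rangle],
\end{equation}
where
\begin{equation*}
\tilde I_t\defeq\sum_{j=0}^t|m|^{2j}\,r_{t-j}*V_j\quad\text{and}\quad V_j\defeq|P^jY_1|^2-\E_y[|P^jY_1|^2].
\end{equation*}
Lemma~\ref{Lem:range} and \eqref{eq:r bound} give $\sum_t\E_y[\|r_t*V_j\|_2^2]\leq C(j+1)^d\|y\|_4^4$. By Minkowski's inequality, discarding the terms with $j\geq1$ changes the series in \eqref{eq:drift} by at most $C|m|^2\|y\|_4^4$. What remains is
\begin{equation*}
\sum_{x,x'}\Cov_y\big[|Y_1(x)|^2,|Y_1(x')|^2\big]\sum_{t\geq0}\langle r_t(\cdot-x),r_t(\cdot-x')\rangle .
\end{equation*}
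By dominated convergence, the inner sum tends to $\Gamma(x-x')$, where $\Gamma\defeq G*\gamma$ and $G\defeq\sum_{t \geq 0}p_{2t}$. The covariance vanishes unless $|x-x'|_1\leq2$. It is a quartic form in the values of $y$ and $\bar y$ next to $x$ and $x'$, and its coefficients are polynomials in the moments $\E[\zeta^i\bar\zeta^j]$, $i,j \leq 2$. For the weights $\sqrt{2d}\,\zeta_*$, it equals
\begin{equation*}
\frac b{(2d)^2}\sum_{\substack{w \neq w'\\ w,w'\sim x,\ w,w'\sim x'}}|y(w)|^2|y(w')|^2 .
\end{equation*}
Here, $\sim$ denotes adjacency, $b=2$ in the real case, and $b=1$ otherwise. Hence the series in \eqref{eq:drift} is at most
\begin{equation*}
\sum_{w\neq w'}|y(w)|^2|y(w')|^2\,\frac2{(2d)^2}\sum_{\substack{x,x'\sim w\\ x,x'\sim w'}}\Gamma(x-x')+o(1)\|y\|_4^4 .
\end{equation*}
By Lemma~\ref{Lem:Green}, the coefficient of $|y(w)|^2|y(w')|^2$ is at most $\gamma(w-w')$. So \eqref{eq:drift} is at most $(-\gamma(0)+o(1))\|y\|_4^4$, and \eqref{eq:Lyapunov} follows.
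\end{proof}

\section{Free energy and zeros}\label{sec:zeros}

\begin{proof}[Proof of Theorem \ref{Thm:free energy}]
Let $n\geq2$. Since $Y_{n-1}\neq0$ and $\E[\log\|Y_{n-1}\|_\infty]>-\infty$, condition \eqref{eq:R} shows that $L_n\defeq\log|Z_n|$ is integrable. For $k<n$, we can write $Z_n=\sum_x\zeta(k,x)a_k(x)$, where $a_k$ is independent of $\zeta(k,\cdot)$ and is supported by at most $(2n+1)^d$ sites. Put $\Theta_k\defeq L_n-\log\|a_k\|_\infty$. We use \eqref{eq:R} at a maximizer of $|a_k|$ for the negative part of $\Theta_k$, and the triangle inequality for its positive part. This gives
\begin{equation*}
\E\big[e^{\nu|\Theta_k|}\,\big|\,\F_k\big]\leq Cn^d .
\end{equation*}
By Jensen's inequality, $\E[e^{|\Theta_k|/\ell}\,|\,\F_k]\leq e$ for some $\ell$ with $1 \leq \ell\leq C\log n$. The martingale differences of $L_n$ are
\begin{equation*}
d_k\defeq\E[L_n|\F_{k+1}]-\E[L_n|\F_k]=\E[\Theta_k|\F_{k+1}]-\E[\Theta_k|\F_k].
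\end{equation*}
They satisfy $\E[e^{|d_k|/\ell}\,|\,\F_k]\leq e^2$, and so $\E[e^{td_k}\,|\,\F_k]\leq\exp(e^2t^2\ell^2)$ for $|t|\leq1/\ell$. For large $n$, it follows that
\begin{equation}\label{eq:concentration}
\log\E\big[\exp\big(\pm n^{-1/2}(L_n-\E[L_n])\big)\big]\leq C\log^2n .
\end{equation}
Thus $(L_n-\E[L_n])/n\to0$ a.\,s.\ and in $L^1$.

Jensen's inequality gives $\limsup_n\E[L_n]/n\leq\varphi(q)/q$ for all $q>0$. Conversely, \eqref{eq:finite volume}, \eqref{eq:Z vs Y} and \eqref{eq:concentration} with $q=n^{-1/2}$ yield
\begin{equation*}
F\leq\frac{\varphi(q)}q\leq\frac{\log\big(c_0^{-2}(2n+1)^d\big)+\log\E[|Z_n|^q]}{q(n-1)}\leq\frac{\E[L_n]}{n-1}+\frac{C\log^2n}{\sqrt n}.
\end{equation*}
Hence $\E[L_n]/n\to F$, which proves the first assertion.

Now let $\zeta=e^{\beta\omega}$ with $\beta\neq0$. If $\theta\neq0$, then $|\zeta|$ has a bounded density. If $\theta=0$, then $\zeta$ has a bounded density on the unit circle. So \eqref{eq:R} holds with $\nu=\frac12$. The functions $u_n(\beta)\defeq\frac1n\log|Z_n|$ and $v_n\defeq\E[u_n]$ are subharmonic. They satisfy $v_n(0)=0$ and $\E[u_n(\beta)^+]\leq\log2+\theta^2/2$. Thus $(v_n)$ is relatively compact in $L^1_{\mathrm{loc}}(\C)$ by \cite[Theorem~4.1.9]{Hormander}, and it converges there to its pointwise limit $F$. The functions $\beta\mapsto\E[|u_n(\beta)-F(\beta)|]$ tend to zero pointwise and are bounded by $2\E[u_n^+]+|v_n|+|F|$. They are therefore locally uniformly integrable and tend to zero in $L^1_{\mathrm{loc}}(\C)$. It remains to recall that $\frac1{2\pi}(\partial_\theta^2+\partial_\eta^2)\log|Z_n|$ is the counting measure of the zeros of the entire function $\beta \mapsto Z_n$.
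\end{proof}

\begin{proof}[Verification of Example \ref{Exa:Gaussian}]
We have $\sigma^2/|m|^2=e^{|\beta|^2}-1$, which gives the formula for $\Lambda$ and the disc in phase I. Further,
\begin{equation*}
\frac{\E[\zeta^i\bar\zeta^j]}{\E[|\zeta|^2]^{(i+j)/2}}\quad\text{has modulus}\quad\exp\Big(\tfrac12(i+j)(i+j-2)\theta^2-\tfrac12(i-j)^2\eta^2\Big).
\end{equation*}
So Theorem~\ref{Thm:dimension}(b) applies when $|\theta|$ is small and $|\eta|$ is large. Let $a\defeq\sqrt{2\log(2d)}$ and $|\theta|-|\eta|>a$. Then \eqref{eq:finite volume} with $n=1$ and $q=a/|\theta|$ gives
\begin{equation*}
F\leq a|\theta|-\tfrac12a^2<\tfrac12(\theta^2-\eta^2)=\log|m| ,
\end{equation*}
which excludes phases I and III. The density of the zeros is obtained by differentiating the formulae for $F$.
\end{proof}

\appendix

\section{Auxiliary results}

\subsection{Sums with a finite range of dependence}

\begin{lemma}\label{Lem:range}
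Let $t\geq1$ and $j\geq0$. Let $V$ be either $|P^jY_t|^2$ or $(P^jY_t)^2$, minus its mean under $\E_y$. Then $\sum_x\E_y[|V(x)|^2]\leq\E[|\zeta|^4]^t\|y\|_4^4$, and for every $a:\Z^d\to\C$,
\begin{equation*}
\E_y\Big[\Big|\sum_xa(x)V(x)\Big|^2\Big]\leq(4(j+t)+1)^d\sum_x|a(x)|^2\,\E_y[|V(x)|^2].
\end{equation*}
\end{lemma}

\begin{proof}
The first bound holds because $P$ is a contraction on $\ell^4$. For the second, note that $V(x)$ and $V(x')$ are independent if $|x-x'|_\infty>2(j+t)$, and use $2|zz'|\leq|z|^2+|z'|^2$ for the remaining pairs.
\end{proof}

\subsection{A zero-one law}

\begin{lemma}\label{Lem:zero-one}
Let $\|\cdot\|_*$ be a translation invariant seminorm such that $\|Y_n\|_*$ converges a.\,s.\ to a finite limit $\Xi$. Then $\Prob(\Xi>0)\in\{0,1\}$.
\end{lemma}

\begin{proof}
Given $\F_k$, choose $x$ with $Y_k(x)\neq0$. Apply Lemma~\ref{Lem:one weight} to \eqref{eq:restart}, with the seminorm $(y_t)_{t}\mapsto\limsup_t\|y_t\|_*$ on sequences. This gives $\Prob(\Xi>0\,|\,\F_k)\geq c_0\,\Prob(\Xi>0)$. The left-hand side tends to $\1_{\{\Xi>0\}}$ a.\,s.
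\end{proof}

\subsection{A Green function inequality}

\begin{lemma}\label{Lem:Green}
Let $d\geq3$ and $G=\sum_{t\geq0}p_{2t}$. There is a symmetric, finitely supported $\gamma:\Z^d\to[0,\infty)$ with $\gamma(0)>0$ such that $\Gamma\defeq G*\gamma$ satisfies
\begin{equation}\label{eq:Green}
\frac2{(2d)^2}\sum_{\substack{x,x'\sim0\\ x,x'\sim w}}\Gamma(x-x')\leq\gamma(w)\quad\text{for all }w\neq0 .
\end{equation}
\end{lemma}

\begin{proof}
The sum is empty unless $|w|_1=2$. Let $\gamma$ take a value $\gamma_1$ at the points $\pm e_i\pm e_j$, $i\neq j$, and a value $\gamma_2$ at the points $\pm2e_i$. Let it vanish at all other $w\neq0$. With $e\defeq e_1+e_2$, inequality \eqref{eq:Green} becomes
\begin{equation}\label{eq:Green 2}
\Gamma(0)+\Gamma(e)\leq d^2\gamma_1\quad\text{and}\quad\Gamma(0)\leq2d^2\gamma_2 .
\end{equation}
It suffices to obtain strict inequalities with $\gamma(0)=0$, since $\gamma(0)$ can then be increased slightly.

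For $d\geq4$, let $\gamma=p_2$ off the origin, so that $\gamma_1=1/(2d^2)$ and $\gamma_2=1/(4d^2)$. We need $\Gamma(0)+\Gamma(e)<\frac12$. Now $\Gamma=(1-\frac1{2d})G-\delta_0$, and $\Gamma(0)=\sum_w\gamma(w)G(w)\geq(1-\frac1d)G(e)$. Hence $\Gamma(e)\leq\frac76\Gamma(0)$. It is known that $G(0)<1.24$ for $d=4$, that $G(0)<1.16$ for $d=5$, and that $G(0)$ decreases in $d$, see \cite[Section~5.9]{Finch}. So $\Gamma(0)<0.16$ and $\Gamma(0)+\Gamma(e)<0.35$.

For $d=3$, let $\gamma_1=1$ and $\gamma_2=0.243$. Write $G_{ijk}\defeq G(i,j,k)$. The exact values in \cite{GB} give
\begin{align*}
G_{000}&<1.5164,&G_{110}&<0.3312,&G_{200}&<0.2574,\\
G_{211}&<0.1918,&G_{220}&<0.1684,&G_{310}&<0.1532 .
\end{align*}
Therefore,
\begin{align*}
\Gamma(0)&=12G_{110}+6\gamma_2G_{200}<4.35,\\
\Gamma(e)&=G_{000}+2G_{200}+G_{220}+4G_{110}+4G_{211}+2\gamma_2(G_{110}+G_{310}+G_{211})<4.63 .
\end{align*}
Since $4.35+4.63<9$ and $4.35<18\gamma_2=4.374$, both inequalities in \eqref{eq:Green 2} are strict.
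\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} M.~Aizenman and S.~Molchanov. Localization at large disorder and at extreme energies: an elementary derivation. \emph{Comm. Math. Phys.} 157 (1993), 245--278.

\bibitem{BLS} C.~L.~Baldwin, C.~R.~Laumann and B.~Spivak. Sign phase transition in the problem of interfering directed paths. \emph{Phys. Rev. B} 97 (2018), 014203.

\bibitem{Biggins} J.~D.~Biggins. Uniform convergence of martingales in the branching random walk. \emph{Ann. Probab.} 20 (1992), 137--151.

\bibitem{CH} P.~Carmona and Y.~Hu. Strong disorder implies strong localization for directed polymers in a random environment. \emph{ALEA} 2 (2006), 217--229.

\bibitem{Comets} F.~Comets. \emph{Directed Polymers in Random Environments}. Lecture Notes in Math. 2175, Springer, 2017.

\bibitem{CV} F.~Comets and V.~Vargas. Majorizing multiplicative cascades for directed polymers in random media. \emph{ALEA} 2 (2006), 267--277.

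\bibitem{CY} F.~Comets and N.~Yoshida. Directed polymers in random environment are diffusive at weak disorder. \emph{Ann. Probab.} 34 (2006), 1746--1770.

\bibitem{CD} J.~Cook and B.~Derrida. Lyapunov exponents of large, sparse random matrices and the problem of directed polymers with complex random weights. \emph{J. Stat. Phys.} 61 (1990), 961--986.

\bibitem{Derrida} B.~Derrida. The zeroes of the partition function of the random energy model. \emph{Physica A} 177 (1991), 31--37.

\bibitem{DES} B.~Derrida, M.~R.~Evans and E.~R.~Speer. Mean field theory of directed polymers with random complex weights. \emph{Comm. Math. Phys.} 156 (1993), 221--244.

\bibitem{FHK} M.~Fels, L.~Hartung and A.~Klimovsky. The phase diagram of the complex continuous random energy model: the weak correlation regime. arXiv:2304.03574.

\bibitem{Finch} S.~R.~Finch. \emph{Mathematical Constants}. Cambridge University Press, 2003.

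\bibitem{GB} M.~L.~Glasser and J.~Boersma. Exact values for the cubic lattice Green functions. \emph{J. Phys. A} 33 (2000), 5017--5023.

\bibitem{HK} L.~Hartung and A.~Klimovsky. The phase diagram of the complex branching Brownian motion energy model. arXiv:1704.05402.

\bibitem{Hormander} L.~H\"ormander. \emph{The Analysis of Linear Partial Differential Operators I}. Second edition, Springer, 1990.

\bibitem{IKM} A.~Iksanov, K.~Kolesko and M.~Meiners. Fluctuations of Biggins' martingales at complex parameters. arXiv preprint, June 2018.

\bibitem{Junk} S.~Junk. Fluctuations of partition functions of directed polymers in weak disorder beyond the $L^2$-phase. arXiv:2202.02907.

\bibitem{JL1} S.~Junk and H.~Lacoin. Strong disorder and very strong disorder are equivalent for directed polymers. arXiv:2402.02562.

\bibitem{JL2} S.~Junk and H.~Lacoin. The tail distribution of the partition function for directed polymers in the weak disorder phase. arXiv:2405.04335.

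\bibitem{JL3} S.~Junk and H.~Lacoin. Coincidence of critical points for directed polymers for general environments and random walks. arXiv:2502.04113.

\bibitem{KK} Z.~Kabluchko and A.~Klimovsky. Complex random energy model: zeros and fluctuations. \emph{Probab. Theory Related Fields} 158 (2014), 159--196.

\bibitem{KH} H.~Kim and D.~A.~Huse. Interfering directed paths and the sign phase transition. \emph{Phys. Rev. B} 83 (2011), 052405.

\bibitem{KM} K.~Kolesko and M.~Meiners. Convergence of complex martingales in the branching random walk: the boundary. \emph{Electron. Commun. Probab.} 22 (2017).

\bibitem{Lacoin} H.~Lacoin. New bounds for the free energy of directed polymers in dimension $1+1$ and $1+2$. \emph{Comm. Math. Phys.} 294 (2010), 471--503.

\bibitem{LT} M.~Ledoux and M.~Talagrand. \emph{Probability in Banach Spaces}. Springer, 1991.

\bibitem{MKSW} E.~Medina, M.~Kardar, Y.~Shapir and X.~R.~Wang. Interference of directed paths in disordered systems. \emph{Phys. Rev. Lett.} 62 (1989), 941--944.

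\bibitem{NSS} V.~L.~Nguyen, B.~Z.~Spivak and B.~I.~Shklovskii. Tunnel hopping in disordered systems. \emph{Sov. Phys. JETP} 62 (1985), 1021--1029.

\end{thebibliography}

\end{document}
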